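\documentclass[10pt, twoside]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{dfn}[theo]{Definition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{ques*}{Questions}

\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}
\def\Hyp{{\mathbb H}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\Cal{{\rm Cal}}
\def\id{{\rm id}}
\def\vol{{\rm vol}}
\def\supp{{\rm supp}\,}
\def\Grid{{\mathcal G}}
\def\brho{\bar\rho}
\def\eps{\epsilon}

\title[Topological symplectic manifolds without symplectic forms]{Closed topological symplectic manifolds that are not cohomologically symplectic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\thispagestyle{plain}

\begin{abstract}
In every sufficiently large dimension $2n$, we construct a closed smooth manifold that has an atlas whose transition maps are symplectic homeomorphisms, although $a^n = 0$ for every real cohomology class $a$ of degree two.
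This manifold is not homotopy equivalent to a closed symplectic manifold.
Thus the basic cohomological obstruction to symplectic forms does not hold in $C^0$-symplectic topology.

The main tool is a homeomorphism that is locally symplectic outside a compact set and greatly enlarges the volume of that set.
We use it to perform volume decreasing surgeries on the twistor space of a hyperbolic eight-manifold until the cohomological volume is zero.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}
By a theorem of Y.~Eliashberg and M.~Gromov, a diffeomorphism that is a uniform limit of symplectic diffeomorphisms is itself symplectic.
A homeomorphism that is such a limit is therefore called \emph{symplectic} \cite{OM, BO}, and an atlas whose transition maps are symplectic homeomorphisms is called a \emph{topological symplectic structure}.
The Darboux charts of a symplectic form are an example.
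If $\omega$ is a symplectic form on a closed manifold $M$ of dimension $2n$, then Stokes' theorem shows that the volume
	\[ \int_M \omega^n = \langle [\omega]^n, [M] \rangle \]
is a cohomological quantity.
In particular, $M$ is \emph{cohomologically symplectic}: some class $a \in H^2 (M;\R)$ satisfies $a^n \ne 0$.
This argument has no evident meaning for a topological atlas.

\begin{ques*}
(i) Is there a closed smooth manifold that admits a topological symplectic structure but no symplectic form?

(ii) Is every closed manifold with a topological symplectic structure cohomologically symplectic?
\end{ques*}

The best known case of the first question, usually attributed to H.~Hofer, concerns spheres.
A positive answer to the second would be the natural way to exclude them.
D.~Joksimovi\'c \cite{Jok} discusses the problem and proves that the even-degree real cohomology groups are nonzero when the symplectic transition maps are Lipschitz.
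Our main result answers both questions.

\begin{theo} \label{thm:main}
There are a closed connected smooth manifold $X$ of dimension $24$ and an integer $m_0$ with the following property.
For every $m \ge m_0$, the manifold $M = X \times \T^{2m}$ admits a topological symplectic structure, and
	\[ a^{12 + m} = 0 \quad \text{for all } a \in H^2 (M;\R). \]
\end{theo}

\begin{cor}
In every sufficiently large even dimension there is a closed smooth manifold that admits a topological symplectic structure, and whose real cohomology ring is not that of any closed symplectic manifold.
\end{cor}

These questions are closely related to those of V.~I.~Arnold \cite{Arn} on the topological nature of helicity.
If a hypersurface bounds a compact domain on which $\omega = d\beta$, then its helicity $\int \beta \wedge (d\beta)^{n - 1}$ is the volume of the domain, again by Stokes' theorem.
In dimension three, the topological invariance of helicity was proved for suspensions by J.-M.~Gambaudo and \'E.~Ghys \cite{GG}.
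S.~M\"uller and P.~Spaeth \cite{MS} extended helicity to continuous isotopies in the regular contact and suspension cases, and also considered higher-dimensional helicities.
O.~Edtmair and S.~Seyfaddini \cite{ES} proved invariance for all nowhere vanishing exact fields, building on the extension of the Calabi invariant to homeomorphisms of surfaces that began with \cite{CGHMSS}.
One might hope for a similar topological version of Stokes' theorem in all dimensions, and deduce a positive answer to (ii) from it.

The next theorem shows how such a principle fails.
The class of \emph{admissible} open symplectic manifolds is defined in Section~\ref{sec:contraction}; it contains $\R^{2d}$.
The plane has coordinates $(s,r)$ and area form $dr \wedge ds$, and $\Delta = (2,3) \times (0,1)$.

\begin{theo} \label{thm:room}
Let $V$ be admissible, $A \subset V$ compact, and $\kappa > 0$.
There is a compact set $K \subset V$ such that for every sufficiently large $T$ there are an integer $m$ and a homeomorphism $\Phi$ of $\R^2 \times V \times \T^{2m}$ with the following properties.
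\begin{enumerate}
\item $\Phi$ is locally symplectic outside the box $[-1,3] \times [-1,T^\kappa] \times K \times \T^{2m}$.
\item Near $\Delta \times A \times \T^{2m}$ we have $\Phi = \Phi_0 \times \id$, where $\Phi_0 \colon \Delta \to \R^2$ is a smooth orientation preserving embedding whose image has area at least $T$.
\end{enumerate}
\end{theo}

A diffeomorphism satisfying (1) preserves the volume of the box, since $\Phi^* \omega - \omega$ then has a compactly supported primitive.
The homeomorphism $\Phi$ multiplies this volume by a factor of order at least $T^{1 - \kappa}$, if $A$ has interior points.
Earlier flexibility results for symplectic homeomorphisms concern submanifolds \cite{BO} and fixed points \cite{BHS}, and rest on quantitative $h$-principles.
Our method is different.

The first part of the paper, Sections~\ref{sec:hofer} to~\ref{sec:homeo}, proves Theorem~\ref{thm:room}.
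Section~\ref{sec:hofer} introduces a parametric version of the one-sided Hofer norm, cf.\ \cite{McD}.
As observed by Eliashberg and L.~Polterovich \cite{EP}, the norm of a commutator is bounded in terms of displacement energy.
Commutators acting on different factors of $\T^{2m}$ multiply to a single commutator, so the cost per factor is small when $m$ is large; compare the use of commuting subgroups in \cite{BIP}.
In Section~\ref{sec:calabi} we remove the Calabi invariant of an isotopy by means of many small bump functions.
These can be moved at almost no cost, in the spirit of Sikorav's trick and of the symmetrization in \cite{BFPS}.
Section~\ref{sec:contraction} applies the commutator estimate at many scales at once, and obtains a contraction that can be iterated.
Section~\ref{sec:homeo} converts the resulting bounds into homeomorphisms.

The second part proves Theorem~\ref{thm:main}.
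In Section~\ref{sec:twistor} we study the twistor space of hyperbolic eight-space, with the symplectic form of A.~Reznikov \cite{Rez} as described by J.~Fine and D.~Panov \cite{FP}.
We find a local surgery that lowers the volume without changing the second cohomology.
In Section~\ref{sec:closed}, Theorem~\ref{thm:room} provides room for so many surgeries on a closed quotient that the top power of the symplectic class vanishes.
The other classes of degree two are removed by monodromy, using a reflection group found by V.~O.~Bugaenko \cite{Bug}.

The integer $m_0$ that our proof produces is very large, and our examples have nonzero second Betti number.
We obtain no result on spheres or in low dimensions.

\section{Topological symplectic manifolds} \label{sec:topo}
We use the definition of L.~Buhovsky and E.~Opshtein \cite{BO}.
A homeomorphism $M \to M'$ between symplectic manifolds is \emph{symplectic} if it is the limit, uniformly on compact sets, of symplectic embeddings into $M'$ of open sets that exhaust $M$.
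This class is closed under composition, inversion and restriction to open subsets \cite{BO}.
A homeomorphism is \emph{locally symplectic} if every point has a neighborhood on which it restricts to a symplectic homeomorphism onto the image.

On a closed manifold, an atlas with locally symplectic transition maps can be refined to one with symplectic transition maps.
Indeed, shrink a finite subatlas, and then restrict the charts to sets whose diameter is less than a suitable Lebesgue number.
It is therefore enough to check the local condition.
The product of a topological symplectic manifold and a symplectic manifold is again topological symplectic.

Our sign convention is $\iota_{X_H} \omega = dH$, and $\phi_H^t$ denotes the isotopy generated by $H$.
Recall that $\phi_H^t \phi_G^t$ is generated by $H_t + G_t \circ (\phi_H^t)^{-1}$, and $(\phi_H^t)^{-1} \phi_G^t$ by $(G_t - H_t) \circ \phi_H^t$.
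Two functions \emph{commute} if their Poisson bracket vanishes.
Functions on a symplectic manifold of dimension $2d$ are integrated against $\omega^d / d!$.
We write $[a,b] = a b a^{-1} b^{-1}$.
Cohomology has real coefficients.

Let $Q = \R^2 / (2\Z)^2$ with coordinate $z = (x,y)$ and area form $dx \wedge dy$, and let $\T^{2m} = Q^m$.
For a dyadic length $\ell = 2^{-k}$, $k \ge 0$, the \emph{grid} $\Grid_\ell$ is the set where $x$ or $y$ belongs to $\ell \Z$.
The components of its complement are the \emph{$\ell$-cells}.

\section{A one-sided Hofer norm for isotopies} \label{sec:hofer}
Let $U$ be a symplectic manifold without closed components.
A \emph{path} in $U$ is an isotopy $\phi = \{ \phi_u \}_{0 \le u \le 1}$, with $\phi_0 = \id$, that is generated by a compactly supported smooth Hamiltonian.
Paths are multiplied pointwise.

\begin{dfn}
A \emph{filling} of $\phi$ is a compactly supported smooth function $G = G_{u,s} (y)$ on $[0,1]^2 \times U$ such that $G_{0,s} = 0$ and, for each $u$, the time-one map of the $s$-dependent Hamiltonian $G_u$ is $\phi_u$.
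We put
	\[ \rho (\phi) = \rho_U (\phi) = \inf_G \, \max G \ge 0. \]
For $H \in C_c^\infty (U)$, we write $\phi_H$ for the path $\{ \phi_H^u \}$, and $\rho (H) = \rho (\phi_H)$.
\end{dfn}

If $\phi$ is generated by $H_u$, then $u H_{us}$ is a filling.
Enlarging $U$ does not increase $\rho_U$.

\begin{lemma} \label{lem:rho}
\begin{enumerate}
\item We have $\rho (\phi \psi) = \rho (\psi \phi) \le \rho (\phi) + \rho (\psi)$. If $\gamma \colon [0,1] \to [0,1]$ is smooth and $\gamma (0) = 0$, then $\rho (\{ \phi_{\gamma (u)} \}) \le \rho (\phi)$.
\item Suppose $\phi$ and $\psi$ have fillings, or generating Hamiltonians, $G$ and $G'$ with $G \le G' + c$ for a constant $c \ge 0$. Then $\rho (\phi \psi^{-1}) \le c$, and hence $\rho (\phi) \le \rho (\psi) + c$.
\item If $\phi^k$ are finitely many paths in disjoint open sets $U_k \subset U$, then $\rho_U (\prod \phi^k) \le \max \rho_{U_k} (\phi^k)$.
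\end{enumerate}
\end{lemma}

\begin{proof}
For (1), compose or reparametrize fillings, and note that $G_{u,s} \circ \psi_u^{-1}$ fills $\psi \phi \psi^{-1}$ if $G$ fills $\phi$.
For (2), the function $(G - G')_{u,s} \circ \phi_{G'_u}^s$ fills $\psi^{-1} \phi$.
For (3), add the fillings.
\end{proof}

In particular, $\rho$ is monotone on functions and subadditive on commuting functions.
We use these facts without further mention.
A compact subset $A$ of a symplectic manifold $O$ is \emph{displaceable in $O$ with energy $e$} if $\phi_S^1 (A) \cap A = \emptyset$ for some $S \in C_c^\infty (O)$ with $\max S - \min S \le e$.
The point of the next lemma is that the first term of the bound does not depend on $n$.

\begin{lemma} \label{lem:commutator}
Let $\Sigma$ be a symplectic manifold, let $f_a, g_a \in C_c^\infty (\Sigma)$ for $1 \le a \le \nu$, and put $h = \sum_a X_{g_a} f_a$.
Suppose that for some Riemannian metric all $X_{f_a}$ and $X_{g_a}$ have length at most $L_0$, and all $X_{g_a} f_a$ are $L_1$-Lipschitz.
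Let $p \in C_c^\infty (\Sigma, [0,1])$ equal $1$ near the supports of all $f_a$ and $g_a$.
Let $q \in C_c^\infty (O, [0,1])$ have support displaceable in $O$ with energy $e$, where $O \times \Sigma$ has no closed components.
Then for all $n \ge 1$ and $T, t > 0$,
	\[ \rho_{O \times \Sigma^n} \Big( T q \prod_{j = 1}^n p (z_j) \sum_{j = 1}^n h (z_j) \Big) \le 2 \nu e \Big( \frac{T}{t^2} + 1 \Big) + 4 \nu^2 L_0 L_1 \, n T t. \]
\end{lemma}

\begin{proof}
On $\Sigma$ consider the path $\gamma_u = \prod_a [\phi_{f_a}^{-ut}, \phi_{g_a}^{-t}]$.
Its $a$-th factor moves points by at most $4 t L_0$, and is generated by
	\[ t \, (f_a \circ \phi_{g_a}^t - f_a) \circ \phi_{f_a}^{ut} = t \int_0^t (X_{g_a} f_a) \circ \phi_{g_a}^s \circ \phi_{f_a}^{ut} \, ds. \]
Hence the Hamiltonian $H_u$ of $\gamma$ satisfies $| H_u - t^2 h | \le 4 \nu^2 L_0 L_1 t^3$.

Let $S$ displace $\supp q$, and choose $q' \in C_c^\infty (O)$ equal to $1$ near $\supp q$, with support still displaced by $S$.
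On $O \times \Sigma^n$ put $\hat q = q \prod p (z_j)$ and $\hat f_a = \hat q \sum f_a (z_j)$, and let $b_a$ be the time-$t$ map of $q' \sum g_a (z_j)$.
Then $\hat f_a \circ b_a = \hat q \sum f_a (\phi_{g_a}^t (z_j))$.
If $f$ is supported in the interior of $\{ p = 1 \}$, the time-$s$ map of $\hat q \sum f (z_j)$ preserves $\hat q$.
It applies $\phi_f^{s \hat q}$ to each $z_j$ in that interior, and the other $z_j$ remain outside it.
It follows that
	\[ \hat\gamma_u = \prod_a \, [\phi_{\hat f_a}^{-ut}, b_a^{-1}] \]
is generated by $\hat q \sum_j H_{u \hat q} (z_j)$.
Therefore
\begin{equation} \label{eqn:short-time}
	\rho \Big( t^2 \hat q \sum h (z_j) \Big) \le \rho (\hat\gamma) + 4 \nu^2 L_0 L_1 n t^3.
\end{equation}

Write one factor of $\hat\gamma$ as $[\alpha_u, b]$.
The map $\phi_S^1 \alpha_u^{-1} \phi_S^{-1}$ commutes with $\alpha_u$ and $b$, since its support is disjoint from theirs.
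Thus $s \mapsto [[\alpha_u, \phi_S^s], b]$ joins the identity to $[\alpha_u, b]$, and it is constant for $u = 0$.
It is a product of two conjugates of $\phi_S^s$ and two conjugates of $\phi_S^{-s}$.
The resulting Hamiltonian is at most $2e$, and its four terms cancel outside a compact set.
So $\rho (\hat\gamma) \le 2 \nu e$.

Finally, let $N = \lceil T / t^2 \rceil$, apply (\ref{eqn:short-time}) with $\sqrt{T / N} \le t$ in place of $t$, and take the $N$-th power of the path.
\end{proof}

Until the end of the proof of Proposition~\ref{pro:contraction}, the letter $C$ denotes absolute constants.

\begin{lemma} \label{lem:grid}
Let $1 \le n \le m$ and $\delta = m^{-1/5}$, and let $\ell$ be a dyadic length.
Let $\Omega \subset Q$ be closed, and $\Omega'$ an open set containing its $\ell$-neighborhood.
Let $p_0, g \in C^\infty (Q,[0,1])$ be supported within distance $\ell / 4$ of $\Omega$ and within distance $\delta \ell / 4$ of $\Grid_\ell$, respectively.
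For $q$, $O$ and $e$ as in Lemma~\ref{lem:commutator},
	\[ \rho_{O \times (\Omega')^n} \Big( T q \prod_{j = 1}^n p_0 (z_j) \cdot \frac{1}{m} \sum_{j = 1}^n g (z_j) \Big) \le C \delta \Big( 1 + \frac{e}{\ell^2} \Big) T + C e. \]
\end{lemma}

\begin{proof}
Multiplying the symplectic form by $\ell^{-2}$ multiplies $T$, $e$ and $\rho$ by $\ell^{-2}$.
We may thus assume $\ell = 1$, on a larger torus.
Choose a one-periodic function $\eta$ on $\R$ with
	\[ |\eta| \le \delta, \qquad -\delta \le \eta' \le 1, \qquad |\eta''| \le C / \delta, \]
and $\eta' \ge 1 - \delta$ within distance $\delta / 4$ of $\Z$.
Let $\chi \colon Q \to [0,1]$ equal $1$ within distance $1/4$ of $\Omega$ and vanish beyond distance $1/2$, with $C^2$-norm at most $C$.
Then
	\[ h = \partial_x (\chi \, \eta (x)) + \partial_y (\chi \, \eta (y)) \ge p_0 g - C \delta. \]
The first summand is $X_{g_1} f_1 + X_{g_2} f_2$, where
	\[ f_1 = \chi \, \eta (x) \cos 2\pi y, \quad g_1 = \frac{\sin 2\pi y}{2\pi}, \quad f_2 = \chi \, \eta (x) \sin 2\pi y, \quad g_2 = - \frac{\cos 2\pi y}{2\pi}, \]
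and the second summand is similar.
Cut off the $g_a$ between the distances $2/3$ and $3/4$ from $\Omega$.
Lemma~\ref{lem:commutator} applies on $\Sigma = \Omega'$, with $\nu = 4$, $L_0 \le C$, $L_1 \le C / \delta$ and some $p \ge p_0$.
The function in the statement is at most $(T / m) \, q \prod p (z_j) \sum h (z_j) + C \delta T$.
Take $t = \delta^2$, and note that $1 / (m t^2) = \delta$.
\end{proof}

\section{Removing the Calabi invariant} \label{sec:calabi}
For a path $\phi$ generated by $H_u$, put $\Cal_u (\phi) = \int_0^u \int_U H_v \, dv$.
This is additive in $\phi$.
By the usual homotopy invariance, it equals $\int_0^1 \int_U G_{u,s} \, ds$ for every filling $G$.
So when $U$ has finite volume, the Calabi invariant gives a lower bound for $\rho$.
We now modify $\rho$ so as to remove this bound.

Let $U$ be connected and noncompact.
A \emph{flat part} of $U$ is a connected open subset $U^\flat$ of full measure, together with a symplectic identification of $U^\flat$ with an open subset of some $\R^{2d} \times Q^m$.
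It is \emph{Euclidean} if $m = 0$.
For each small $w > 0$, fix a smooth $\Z^2$-periodic function $c_w \colon \R^2 \to [0,1]$ that vanishes within distance $w / 2$ of $\Grid_1$ and equals $1$ at distance at least $w$.
For a dyadic length $\eps$, let $\beta$ be the product of the functions $c_w (z / \eps)$ over all the planar factors of $\R^{2d} \times Q^m$.
It consists of one bump in each cube of the $\eps$-lattice.
For $H \in C_c^\infty (U^\flat)$ and small $\eps$, let $[H] \in C_c^\infty (U^\flat)$ be the function which on each cube is $\beta$ times the value of $H$ at the center.
The map $H \mapsto [H]$ is linear, and for fixed $\eps$ and $w$ all functions $[H]$ commute.
We abbreviate $\limsup_{\eps \to 0} \limsup_{w \to 0}$ by $\limsup$.

\begin{lemma} \label{lem:bumps}
Let $H_u$ be a smooth compactly supported family of functions on $U^\flat$ with $H_0 = 0$ and $\int H_u = 0$.
Then $\rho (\{ \phi_{[H_u]}^1 \}) = O (\eps)$, uniformly in $w$.
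\end{lemma}

\begin{proof}
Since $U^\flat$ is connected, a partition of unity and the compactly supported Poincar\'e lemma express $H_u$ as a finite sum of terms $\partial_i L_u$.
Here each $L_u$ is a smooth family supported in a ball, and $L_0 = 0$.
Up to a uniform error $O (\eps)$, we may replace $\partial_i L_u$ by $(L_u (\cdot + \eps e_i) - L_u) / \eps$.
Let $S$ be a compactly supported function with $X_S = \partial_i$ near the ball.
Then $[L_u (\cdot + \eps e_i)] = [L_u] \circ \phi_S^\eps$ for small $\eps$.
The corresponding factor of the path is thus $[\phi_S^{-\eps}, \alpha_u]$, where $\alpha_u$ is the time-one map of $[L_u] / \eps$.
The family $s \mapsto [\phi_S^{-s \eps}, \alpha_u]$ gives a filling bounded by $\eps (\max S - \min S)$.
\end{proof}

\begin{dfn}
Fix $\zeta \in C_c^\infty (U^\flat)$ with $\zeta \ge 0$ and $\int \zeta = 1$, and put
	\[ \brho (\phi) = \brho_U (\phi) = \limsup \, \rho_U \big( \{ \phi_u \circ \phi_{[\zeta]}^{- \Cal_u (\phi)} \} \big), \qquad \brho (H) = \brho (\phi_H). \]
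\end{dfn}

Let $H_u$ be any smooth compactly supported family on $U^\flat$ with $H_0 = 0$.
Lemma~\ref{lem:bumps}, applied to $H_u - (\int H_u) \zeta$, gives
\begin{equation} \label{eqn:any-bumps}
	\brho (\phi) \le \limsup \, \rho \big( \{ \phi_u \circ \phi_{[H_u]}^{-1} \} \big) + \max \zeta \cdot \max_u \Big| \Cal_u (\phi) - \int H_u \Big|.
\end{equation}
In particular, $\brho$ does not depend on $\zeta$.
It follows that $\brho_U \le \brho_D$ for paths in an open cube $D \subset U^\flat$.

\begin{lemma} \label{lem:brho}
\begin{enumerate}
\item The functional $\brho$ is subadditive, and is not increased by reparametrization. For $H \ge 0$ we have $\brho (H) \le \max H$.
\item $\rho (\phi) \le \brho (\phi) + \max \zeta \cdot \max_u | \Cal_u (\phi) |$.
\item If $\phi$ has a nonpositive filling, then $\brho (\phi) = 0$.
\item Let $\phi$ be a path in an open set $U' \subset U$ with $\rho_{U'} (\phi) < a$. If $P \in C_c^\infty (U)$ satisfies $P \ge 1_{U'}$, then $\brho_U (\phi) \le \brho_U (a P)$.
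\item If $P, P' \in C_c^\infty (U)$ are nonnegative and $\int P = \int P'$, then $\rho (\phi_P \phi_{P'}^{-1}) \le \brho (P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from Lemma~\ref{lem:rho}.
For subadditivity, note that if $b$ and $b'$ are the correcting paths of $\phi$ and $\psi$, then $\rho (\phi \psi b' b) = \rho (b \phi \cdot \psi b') \le \rho (\phi b) + \rho (\psi b')$.

For (3), let $G \le 0$ be a filling and $\xi \in C_c^\infty (U^\flat, [0,1])$.
Since $0 \le \beta \le 1$, we have $G \le [\xi G] + O (\eps)$.
The function $[\xi G]$ fills $\{ \phi_{[H_u]}^1 \}$, where $H_u = \int_0^1 \xi G_{u,s} \, ds$.
So the first term on the right of (\ref{eqn:any-bumps}) vanishes by Lemma~\ref{lem:rho}(2).
The second is arbitrarily small for a suitable $\xi$, because $U^\flat$ has full measure.

For (4), take a filling $G$ in $U'$ with $\max G < a$.
Since $G_{0,s} = 0$, there is a smooth $\gamma \colon [0,1] \to [0,1]$ with $\gamma (0) = 0$ and $G_{u,s} \le a \gamma (u) P$.
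Then $\{ \phi_{aP}^{-\gamma (u)} \phi_u \}$ has a nonpositive filling, and (1) and (3) apply.

In (5) the Calabi invariant vanishes, so $\rho (\phi_P \phi_{P'}^{-1}) \le \brho (P) + \brho (-P') = \brho (P)$.
\end{proof}

\section{The contraction estimate} \label{sec:contraction}
\begin{dfn} \label{def:admissible}
A compact set $A \subset O$ is \emph{split displaceable} in $O$ with energy $e$ if there are commuting functions $q_1, q_2 \in C_c^\infty (O,[0,1])$ such that $q_1 + q_2 \ge 1$ near $A$ and each $\supp q_i$ is displaceable in $O$ with energy $e$.

A connected noncompact symplectic manifold $V$ is \emph{admissible} if every compact subset is split displaceable in $V$, and $V$ is exhausted by connected relatively compact open sets that have Euclidean flat parts.
\end{dfn}

Let $N$ be connected and noncompact, with a Euclidean flat part.
Let $\Omega_* \subset Q$ be open and connected, and $m \ge 3$.
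Put $U = N \times \Omega_*^m$, with flat part $N^\flat \times \Omega_*^m$.

\begin{prop} \label{pro:contraction}
Let $A$ be split displaceable with energy $e$ in a connected open set $O \subset N$.
Let $\Omega$ be a union of closed $\ell$-cells, and $\Omega' \subset \Omega_*$ a connected open set containing its $\ell$-neighborhood.
Suppose $P, P' \in C_c^\infty (U)$ satisfy
	\[ 0 \le P \le 1_{A \times \Omega^m}, \qquad P' \ge 1_{O \times (\Omega')^m}. \]
Then $\brho_U (T P) \le \brho_U (T' P')$ for all $T > 0$, where
	\[ T' = C_0 \, m^{-1/5} \Big( 1 + \frac{e}{\ell^2} \Big) T + C_0 (e + m^2 \ell^2) \]
and $C_0$ is an absolute constant.
\end{prop}

\begin{proof}
Put $\delta = m^{-1/5}$, $\ell_k = 2^{-k} \ell$ and $U' = O \times (\Omega')^m$.
We choose, in this order, a small $\sigma > 0$, a small $\eps = \ell_{k_0}$, a large integer $k_1 > k_0$, and a small $w$.

\emph{Step 1: commuting cut-off functions.}
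Given $\sigma$, choose $\chi \in C_c^\infty (O,[0,1])$ equal to $1$ near $A$ with $\chi \le q_1 + q_2$, and a finite union $B$ of closed dyadic cubes in $N^\flat \cap {\rm int} \{ \chi = 1 \}$, such that $\vol (\supp \chi \setminus B) < \sigma$.
For small $\eps$, the set $B$ is a union of $\eps$-cubes.

Choose $c_0, \ldots, c_{k_1} \in C^\infty (Q,[0,1])$ with the following properties.
The function $c_k$ vanishes near $\Grid_{\ell_k}$ and equals $1$ at distance at least $2 w \eps$ from it; $c_{k - 1} = 1$ near $\supp c_k$; and $c_{k_0} (z) = c_w (z / \eps)$.
This is achieved by letting the gaps along the grids widen with $k$.
Choose $p_0 \in C^\infty (Q,[0,1])$ equal to $1$ on $\Omega$, and supported in $\Omega \cup {\rm int} \{ c_0 = 0 \}$ within distance $w \eps$ of $\Omega$.
Define
	\[ \Pi = \chi \prod_{j = 1}^m p_0 (z_j), \qquad F = \Pi - 1_{B \times \Omega^m} \, \beta. \]
Then $F$ is smooth, $0 \le F \le \Pi$, and $\int F \le 4^m \sigma$ for small $w$.
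The functions $\chi$, $p_0 (z_j)$, $c_k (z_j)$, and the restrictions of $\beta$ to cubes in $\{ \chi = 1 \} \times \Omega^m$, all commute.
We claim that
\begin{equation} \label{eqn:claim}
	\rho_{U'} (T F) < T'.
\end{equation}

\emph{Step 2: decomposition into scales.}
Put $x_k = \frac{1}{m} \sum_j c_k (z_j)$, so that $1 \ge x_0 \ge \cdots \ge x_{k_1} \ge 0$.
Subdivide the integral $1 = \int_0^1 6 x (1 - x) \, dx$ at these points.
This gives
	\[ 1 \le 3 (1 - x_0) + 6 \sum_{k = 1}^{k_1} (x_{k - 1} - x_k) \, x_{k - 1} (1 - x_k) + 3 x_{k_1}. \]
Hence $F \le F_1 + F_2 + F_3$ for the commuting functions
	\[ F_1 = 3 \Pi (1 - x_0), \quad F_2 = 6 \Pi \sum_{k = 1}^{k_1} (x_{k - 1} - x_k) \, x_{k - 1} (1 - x_k), \quad F_3 = 3 x_{k_1} F. \]
For small $w$, the functions $p_0$ and $g = 1 - c_k$ satisfy the hypotheses of Lemma~\ref{lem:grid} at the length $\ell_k$, for every $k \le k_1$.
In $F_1$, bound $\chi$ by $q_1 + q_2$ and apply that lemma to the two commuting terms.
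We obtain
	\[ \rho_{U'} (T F_1) \le C \delta (1 + e / \ell^2) T + C e. \]

\emph{Step 3: the intermediate scales.}
The function $p_0 c_k$ is the sum of two commuting functions, supported in the even and in the odd rows of $\ell_k$-cells in $\Omega$.
Each support is displaceable in $\Omega'$ with energy $\ell_k^2$.
Indeed, take a smoothed triangular wave $S (x)$ of period $2 \ell_k$, with $0 \le S \le \ell_k^2$ and $S' = \pm \ell_k$ near the support.
Its time-one map moves the support vertically by one row, and we cut $S$ off near the trajectory.

Put $a_k = c_{k - 1} - c_k$, and expand
	\[ F_2 = \frac{6 \Pi}{m^3} \sum_{i,l,j} \sum_k a_k (z_i) \, c_{k - 1} (z_l) \, (1 - c_k (z_j)). \]
Since $\sum_k a_k \le 1$, the triples with a repeated index contribute at most $18 / m \le 18 \delta$ pointwise.
For fixed $i \ne l$ and $k$, the remaining terms add up to
	\[ \frac{6}{m^2} \, q \prod_{j \ne i,l} p_0 (z_j) \cdot \frac{1}{m} \sum_{j \ne i,l} (1 - c_k (z_j)), \qquad q = \chi \cdot (p_0 a_k) (z_i) \cdot (p_0 c_{k - 1}) (z_l). \]
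For indices $k$ of the same parity, the supports of the $p_0 a_k$ have pairwise disjoint neighborhoods $O_k \subset \Omega'$.
By the preceding paragraph, $q$ is the sum of two commuting functions whose supports are displaceable in $O \times O_k \times \Omega'$ with energy $\ell_{k - 1}^2 = 4 \ell_k^2$.
By Lemma~\ref{lem:grid}, the value of $\rho$ on $T$ times the displayed function, computed in $U' \cap \{ z_i \in O_k \}$, is at most $C \delta T / m^2 + C \ell^2$.
By Lemma~\ref{lem:rho}(3), the same bound holds for the sum over all $k$ of one parity.
Summing over both parities and all pairs $(i,l)$ gives
	\[ \rho_{U'} (T F_2) \le C \delta T + C m^2 \ell^2. \]
This bound does not depend on the number of scales.

\emph{Step 4: the finest scale.}
We have $F_3 = \frac{3}{m} \sum_l (p_0 c_{k_1}) (z_l) \, F^l$, where $F^l$ is defined like $F$ with the variable $z_l$ omitted.
It is a function on the connected manifold $\Sigma = O \times (\Omega')^{m - 1}$ with values in $[0,1]$.
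As $w \to 0$, its support shrinks into any neighborhood of a compact set of volume less than $4^m \sigma$, namely $\supp \chi \times \Omega^{m - 1}$ with the open $\eps$-cubes of $B \times \Omega^{m - 1}$ removed.
Take a nonnegative function equal to $1$ near this set and of integral less than $4^m \sigma$, and subtract a multiple of a fixed bump function.
If $\sigma$ is small, we get $h \in C_c^\infty (\Sigma)$ with $\int h = 0$ and $F^l \le h + \delta$ for all small $w$.

The function $h$ does not depend on $k_1$ or $w$.
As in the proof of Lemma~\ref{lem:bumps}, it is a finite sum of partial derivatives in Darboux charts, and so has the form $\sum X_{g_a} f_a$.
Apply Lemma~\ref{lem:commutator} with $n = 1$ and with $q$ either half of $p_0 c_{k_1}$, so that the energy is $\ell_{k_1}^2$.
Choosing first $t$ small and then $k_1$ large makes the bound in that lemma as small as we like.
Thus $\rho_{U'} (T F_3) \le C \delta T$.
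This proves (\ref{eqn:claim}) for a suitable $C_0$.

\emph{Step 5: conclusion.}
By (\ref{eqn:claim}) and Lemma~\ref{lem:brho}(2) and (4),
	\[ \rho_U (T F) \le \brho_U (T' P') + 4^m \sigma T \max \zeta. \]
Choose $\xi \in C_c^\infty (N^\flat,[0,1])$ equal to $1$ on $B$.
Then $P \le F + [\xi P] + O (\eps)$.
Indeed, on $B \times \Omega^m$ we have $F = 1 - \beta$ and $[\xi P] = \beta P + O (\eps)$, and elsewhere $F = \Pi \ge P$.
For small $\eps$, the functions $F$ and $[\xi P]$ commute by Step 1.
Hence
	\[ \rho_U (\phi_{TP} \, \phi_{T [\xi P]}^{-1}) \le \rho_U (T F) + O (\eps). \]
Now apply (\ref{eqn:any-bumps}) with $H_u = u T \xi P$, use $\int (1 - \xi) P \le 4^m \sigma$, and let $\sigma \to 0$.
\end{proof}

\begin{cor} \label{cor:small}
There is $d_0$ such that the following holds whenever $U$ has a flat part and $\dim U \ge 2 d_0$.
Given $v, a > 0$ and a point of $U^\flat$ with dyadic coordinates, every sufficiently small cube $D$ of dyadic side length centered at that point supports a function $P \ge 0$ with $\int P = v$ and $\brho_D (P) < a$.
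\end{cor}

\begin{proof}
Write $\dim U = 2m + 2$, and first take $D = (-1,1)^{2m + 2}$, that is, $N = \Omega_* = (-1,1)^2$.
For $0 \le i \le j$ put $\ell_i = 8^{i - j - 2}$ and
\begin{align*}
	A_i &= [-\ell_i, \ell_i]^2, & \Omega_i &= [-\tfrac12 - \ell_i, \tfrac12 + \ell_i]^2, \\
	O_i &= (-5 \ell_i, 5 \ell_i)^2, & \Omega_i' &= (-\tfrac12 - 3 \ell_i, \tfrac12 + 3 \ell_i)^2.
\end{align*}
A translation displaces a neighborhood of $A_i$ in $O_i$ with energy $12 \ell_i^2$.
Choose smooth functions $0 \le P_i \le 1_{A_i \times \Omega_i^m}$ with $\int P_0 = \ell_0^2$ and $P_{i + 1} = 1$ on $O_i \times (\Omega_i')^m$.
If $13 C_0 m^{-1/5} \le 1/128$, Proposition~\ref{pro:contraction} gives
	\[ \brho_D (T_i P_i) \le \brho_D (T_{i + 1} P_{i + 1}), \qquad T_{i + 1} = T_i / 128 + C_0 (12 + m^2). \]
Start with $T_0 = v / \ell_0^2 = 64^{j + 2} v$.
Then $\int T_0 P_0 = v$ and
	\[ \brho_D (T_0 P_0) \le T_j \le 2^{12 - j} v + 2 C_0 (12 + m^2). \]
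For large $j$, this is bounded by a constant that does not depend on $v$.

Our bump functions are compatible with dyadic dilations and, for small $\eps$, with dyadic translations.
So replacing $P$ by $\lambda^2 P (\cdot / \lambda)$ and $D$ by $\lambda D$, for a dyadic length $\lambda$, multiplies $\brho$ by $\lambda^2$.
Since $v$ was arbitrary, the corollary follows.
\end{proof}

\section{Homeomorphisms that change the enclosed volume} \label{sec:homeo}
For a Hamiltonian $G_s$ on $U$, the \emph{suspension}
\begin{equation} \label{eqn:suspension}
	(s,r,y) \mapsto \big( s, \, r + G_s (\phi_G^s (y)), \, \phi_G^s (y) \big)
\end{equation}
preserves the form $dr \wedge ds + \omega$ on $\R^2 \times U$.
The next lemma combines two suspensions, each controlled on one side only.
It is related to the gluing construction of F.~Lalonde and D.~McDuff \cite{LM}.

\begin{lemma} \label{lem:interpolation}
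Let $\psi$ be a path in $U$ with $\rho (\psi) < a$ and $\rho (\psi^{-1}) < a$, and let $s_0 < s_1$.
There is a Hamiltonian isotopy $\Theta_u$ of $\R^2 \times U$ that is the identity for $s \le s_0$ and for $y$ outside a compact set, equals $\id \times \psi_u$ for $s \ge s_1$, and changes $r$ by less than $5a / (s_1 - s_0)$.
\end{lemma}

\begin{proof}
By an area preserving affine change of $(s,r)$, we may assume $[s_0,s_1] = [0,1]$.
For some $c > 0$, the path $\psi$ has fillings $G^+ < a - c$ and $G^- > -a + c$; the second comes from inverting a filling of $\psi^{-1}$.
After a slight reparametrization in $s$ they vanish near $s = 0$ and $s = 1$, and we extend them by zero.
Let $\Psi_u^\pm$ be the suspensions of $G_u^\pm$.
The isotopies $(\Psi_u^\pm)^{-1}$ are symplectic and are the identity for $s \le 0$.
So they have Hamiltonians $H_u^\pm$ vanishing there.
These do not depend on $r$, vanish for $y$ outside a compact set, and agree with the Hamiltonian of $\psi^{-1}$ for $s \ge 1$.

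Interpolate by a function of $r$ between $H^-$ on $\{ r \le -c \}$ and $H^+$ on $\{ r \ge c \}$, and let $\Xi_u$ be the resulting isotopy.
Since $(\Psi_u^\pm)^{-1}$ maps $\{ \pm r \ge a \}$ into $\{ \pm r > c \}$ for all $u$, it agrees with $\Xi_u$ on $\{ \pm r \ge a \}$.
Consequently $\Xi_u^{-1} (\{ r = 0 \}) \subset \{ |r| < a \}$.

By a partition of unity in $r$, make the Hamiltonian of $\Xi_u^{-1}$ periodic in $r$ with period $4a$, without changing it on $\{ |r| \le a \}$.
It is unchanged for $s \notin (0,1)$ and for $y$ outside a compact set.
Its isotopy $\Theta_u$ keeps each hypersurface $\{ r = 4aj \}$, $j \in \Z$, inside $\{ |r - 4aj| < a \}$.
A point between two consecutive hypersurfaces stays between their images, so $r$ changes by less than $5a$.
\end{proof}

\begin{prop} \label{pro:homeo}
Suppose $U$ has a flat part and $\dim U \ge 2 d_0$.
Let $H \in C_c^\infty (U)$ be nonnegative and equal to $T > 0$ on a nonempty open set $U_1$, and let $a \ge 1$ satisfy $\brho (H) < a$.
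Then there are a compact set $L' \subset U$ and a homeomorphism $\Phi$ of $\R^2 \times U$ that is the identity for $y \notin L'$ and is locally symplectic outside $[-1,3] \times [-1,11a] \times L'$.
On $\Delta \times U_1$ it equals $\Phi_0 \times \id$, with $\Phi_0$ as in Theorem~\ref{thm:room}.
\end{prop}

\begin{proof}
Put $D_0 = U$ and $P_0 = H$.
Corollary~\ref{cor:small} gives nested relatively compact cubes $D_1 \supset D_2 \supset \cdots$ shrinking to a point, and functions $P_k \ge 0$ supported in $D_k$, with $\int P_k = \int H$ and $\brho_{D_k} (P_k) < 4^{-k} a$.
By Lemma~\ref{lem:brho}(5), both $\phi_{P_k} \phi_{P_{k + 1}}^{-1}$ and its inverse have $\rho_{D_k} < 4^{-k} a$, for every $k \ge 0$.
Apply Lemma~\ref{lem:interpolation} to this path in $D_k$ and the interval $[2^{-k - 1}, 2^{-k}]$.
We obtain an isotopy $\Theta^k_u$ that changes $r$ by less than $10 a \, 2^{-k}$.
Put
	\[ h_u^k = \Theta_u^0 \circ \cdots \circ \Theta_u^{k - 1} \circ (\id \times \phi_{P_k}^u). \]
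For $i < k$, this equals $\Theta_u^i \circ (\id \times \phi_{P_{i + 1}}^u)$ over the $i$-th interval.
Thus for $k' \ge k \ge 1$, the maps $h_u^{k'}$ and $h_u^k$ agree on $\{ s \ge 2^{-k} \}$.
Both preserve $\{ s \le 2^{-k} \}$, and move its points by amounts that tend to zero uniformly as $k \to \infty$.
So the $h_u^k$ and their inverses converge uniformly, also in $u$.
The limit $h_u$ is an isotopy of symplectic homeomorphisms.
It is the identity for $s \le 0$ and for $y$ outside a compact set $L \supset \supp H$, it equals $\id \times \phi_H^u$ for $s \ge 1$, and it changes $r$ by less than $10a$.

Choose smooth nonincreasing functions $\vartheta$ and $\lambda$ that pass from the constant $1$ to the constant $0$ on $[2,3]$ and on $[0,1]$, respectively.
On the complement of the box $[0,1] \times [0,10a] \times L$, define
\[ j_u (s,r,y) = \begin{cases}
	\big( s, \, r + u \lambda (r) \vartheta' (s) H (y), \, \phi_H^{u \lambda (r) \vartheta (s)} (y) \big) & \text{if } s > 1, \\
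	h_u (s,r,y) & \text{if } s \le 1 \text{ and } r < 0, \\
	(s,r,y) & \text{otherwise.}
\end{cases} \]
The formulas match continuously.
The first defines a diffeomorphism of $\{ s > 1 \}$, because it preserves $s$ and $H$, and $\lambda' \vartheta' H \ge 0$.
The map $h_u$ preserves the column $[0,1] \times \R \times L$, and sends the part below the box into $\{ r < 10a \}$.
Hence $j_u$ is injective, and by invariance of domain it is an isotopy of open embeddings starting at the inclusion.
Outside $[0,3] \times [0,10a] \times L$, the map $j_1$ agrees locally with the identity, with $h_1$, or with a suspension (\ref{eqn:suspension}).
So it is locally symplectic there.

Let $L'$ be a compact neighborhood of $L$, let $\mathcal B = [-\frac12, \frac32] \times [-\frac12, 11a] \times L'$, and let $\mathcal E$ be the complement of $\mathcal B$.
We use the isotopy extension theorem of R.~D.~Edwards and R.~C.~Kirby \cite[Corollary 1.2]{EK}: an isotopy of open embeddings of a neighborhood of a compact subset of a manifold, starting at the inclusion, agrees on that subset with an ambient isotopy.
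It gives an ambient isotopy $\Phi'_u$ equal to $j_u$ on $\partial \mathcal B$.
By continuity in $u$, we have $j_1 (\mathcal E) \subset \Phi'_1 (\mathcal E)$.
Equality holds, because $j_1$ is open, is proper on the closure of $\mathcal E$, and $\mathcal E$ is connected.
So $\Phi = j_1$ on $\mathcal E$ and $\Phi = \Phi'_1$ on $\mathcal B$ define a homeomorphism.
On $\Delta \times U_1$ it is the product of the identity and $\Phi_0 (s,r) = (s, r + T \lambda (r) \vartheta' (s))$, whose image has area $1 + T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:room}]
Fix an integer $j > 10 / \kappa$.
Choose $\chi_0, \ldots, \chi_j \in C_c^\infty (V,[0,1])$ inductively, with $\chi_0 = 1$ near $A$, and $\chi_{i + 1} = 1$ on a connected open set $O_i$ in which $\supp \chi_i$ is split displaceable.
Let $N$ be a connected relatively compact open set that contains all the supports and has a Euclidean flat part.
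Let $K$ be its closure, and $U = N \times Q^m$.
Apply Proposition~\ref{pro:contraction} $j$ times, with $\ell = 1$ and $\Omega = \Omega' = Q$.
This gives
	\[ \brho_U (T \chi_0) \le C' (m^{-j/5} T + m^2), \]
where $C'$ does not depend on $m$ or $T$.
For $m = \lceil T^{5/j} \rceil$ and large $T$, the right-hand side is less than $a = T^\kappa / 11$.
Apply Proposition~\ref{pro:homeo} to $H = T \chi_0$, and extend $\Phi$ by the identity.
\end{proof}

\section{The twistor space of hyperbolic eight-space} \label{sec:twistor}
Let $\mathcal J = SO (8) / U (4)$ be the twelve-dimensional manifold of orthogonal complex structures on $\R^8$ that induce the standard orientation.
The twistor space of $\Hyp^8$ is the $\mathcal J$-bundle $\mathcal Z = G / U (4)$ over $\Hyp^8$, where $G = SO_0 (8,1)$.
It is the coadjoint orbit of the functional $\lambda$ dual to a complex structure $J_0 \in \mathfrak{so} (8) \subset \mathfrak{so} (8,1)$.
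Hence it has a $G$-invariant symplectic form $\omega$, whose pull-back to $G$ is a multiple of $d \langle \lambda, g^{-1} dg \rangle$ \cite{Rez, FP}.
Let $\tau$ be the restriction of $\omega$ to the fiber $\mathcal J$; it is symplectic.

The map $\xi (J) = J e_8$ fibers $\mathcal J = SO (7) / U (3)$ over $S^6 \subset \R^7$, with fiber $SO (6) / U (3) = \CP^3$.
Since $Spin (6) = SU (4)$, we have $\mathcal J = \mathbb P (\mathcal S)$ for the bundle $\mathcal S = Spin (7) \times_{SU (4)} \C^4$.
In particular, $\mathcal J$ is simply connected and $H^2 (\mathcal J) = \R$.
We rescale $\omega$ so that $[\tau] = c_1 (\mathcal O (1))$.
Then $\tau$ is the Chern form of $\mathcal O (1)$ for the connection induced by the invariant connection of $\mathcal S$.
Indeed, the two forms differ by the differential of an $SO (7)$-invariant one-form, which vanishes because $U (3)$ contains a maximal torus.
Moreover $c_3 (\mathcal S) \ne 0$, since otherwise $[\tau]^4 = 0$.

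Define
	\[ V = \{ (J,p) \in \mathcal J \times \R^7 \mid p \perp \xi (J) \}, \qquad \omega_V = \tau + d \langle p, d\xi \rangle, \]
and $V_R = \{ |p| \le R \}$.
Thus $V$ is a $\CP^3$-bundle over $T^* S^6$.
The analog of the next lemma for $\Hyp^4$ appears in \cite{FP}.

\begin{lemma} \label{lem:splitting}
The manifold $\mathcal Z$ is symplectomorphic to $\{ s > 0 \} \subset \R^2 \times V$.
For fixed $R$ and all $L \ge 1$, the subset $[\frac12, 6] \times [-L,L] \times V_R$ lies over a ball in $\Hyp^8$ of radius $2 \log L + O (1)$.
\end{lemma}

\begin{proof}
Use the upper half-space model with coordinates $(x,y) \in \R^7 \times \R_{> 0}$.
Write $g \in G$ as $a k$, where $k \in SO (8)$ and $a$ is the dilation by $y$ followed by the translation by $x$.
Then $g^{-1} dg = k^{-1} dk + k^{-1} (a^{-1} da) k$, and the $\mathfrak{so} (8)$-component of $a^{-1} da$ is $\pm y^{-1} \sum_i dx_i \; e_i \wedge e_8$.
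With $J = k J_0 k^{-1}$, we obtain
	\[ \omega = \tau + c \, d \big( y^{-1} \langle \xi (J), dx \rangle \big) \]
for a constant $c \ne 0$.
Put $s = 1 / y$, and write $c x = - r \xi - p / s$ with $p \perp \xi$.
Then $c \, y^{-1} \langle \xi, dx \rangle = - s \, dr + \langle p, d\xi \rangle$, and so $\omega = dr \wedge ds + \omega_V$.
On the given subset, $\frac16 \le y \le 2$ and $|x| = O (L)$, which gives the bound on the radius.
\end{proof}

\begin{lemma} \label{lem:admissible}
The manifold $V$ is admissible.
\end{lemma}

\begin{proof}
Trivialize $\mathcal S$ unitarily over $\R^6 = S^6 \setminus \{ \text{pt} \}$.
There $\tau$ is the Fubini--Study form plus the differential of a one-form $\sum_i A_i \, d\xi_i$, where the $\xi_i$ are coordinates on $\R^6$.
Adding $A_i$ to the momenta identifies this part of $V$ with $T^* \R^6 \times \CP^3$.
Removing a hyperplane from $\CP^3$ leaves an open subset of $\R^{18}$.
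We have only removed submanifolds of codimension at least two, so the interior of each $V_R$ has a Euclidean flat part.

The group $SO (6)$ that fixes the poles $\pm e_7$ acts on $V$.
Its equivariant moment map is the sum of those of $\mathcal J$ and $T^* S^6$.
Let $f$ be the Pfaffian of this moment map.
It commutes with the invariant function $|p|^2$.
Over the poles, the cotangent contribution vanishes, and the moment map is a fixed nonzero multiple of $J |_{\R^6}$.
This is an orthogonal complex structure on $\R^6$, and it induces opposite orientations at the two poles.
So after scaling, $f = 1$ over one pole and $f = -1$ over the other.

Let $\theta \colon \R \to [0,1]$ equal $0$ near $-1$ and $1$ near $1$, and let $\chi \in C_c^\infty (\R,[0,1])$ equal $1$ near $[0,R^2]$.
The functions $q_1 = \chi (|p|^2) \theta (f)$ and $q_2 = \chi (|p|^2) (1 - \theta (f))$ commute, and their sum is $1$ near $V_R$.
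The projection of each support to $S^6$ misses a pole, so there is a function on $S^6$ with no critical point on it.
The flow of the pull-back of this function translates $p$ by multiples of its gradient, and eventually displaces the support.
\end{proof}

Write $\omega_0 = dr \wedge ds + d \langle p, d\xi \rangle$ for the standard form on $\R^2 \times T^* S^6$, and also for its pull-back to bundles over this manifold.

\begin{lemma} \label{lem:surgery}
There are a closed disk $D \subset \R^2$, a number $R$, an integer $v > 0$, and a $\CP^3$-bundle $E$ over $D \times \{ |p| \le R \} \subset \R^2 \times T^* S^6$ with a closed two-form $\tau_E$, such that
\begin{enumerate}
\item $(E,\tau_E)$ coincides with $(D \times V_R, \tau)$ near the boundary;
\item $\tau_E + \omega_0$ is symplectic;
\item $\int_E \tau_E^{10} = -v$ for the symplectic orientation.
\end{enumerate}
\end{lemma}

\begin{proof}
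Let $\alpha \in \pi_6 (BSU (4))$ classify $\mathcal S$, and let $\beta$ generate $\pi_8 (BSU (4)) = \Z$, on which $c_4$ is nonzero.
The Whitehead product $[\alpha,\beta]$ lies in the finite group $\pi_{12} (SU (4))$.
So $\alpha \vee k \beta$ extends over $S^6 \times S^8$ for nonzero integers $k$ of either sign.
We obtain an $SU (4)$-bundle $\mathcal S'$ over $S^6 \times S^8$ that is the pull-back of $\mathcal S$ near $S^6 \times \{ \infty \}$.
Choose a unitary connection that is the pulled back one there, and let $\tau_E$ be the induced Chern form of $\mathcal O (1)$ on $\mathbb P (\mathcal S')$.
Its class $h$ satisfies $h^4 + c_3 h + c_4 = 0$.
Since $c_3^2 = c_4^2 = 0$, we get
	\[ h^{10} = 2 c_3 c_4 h^3 \ne 0, \]
and the sign of $k$ determines the sign of the integer $\int \tau_E^{10}$.

The tangent bundle of $S^6$ plus a trivial line is trivial, so $S^6 \times \R^8$ and $\R^2 \times T^* S^6$ are diffeomorphic over $S^6$.
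The restriction of $(\mathbb P (\mathcal S'), \tau_E)$ to $S^6 \times \R^8$ thus agrees with $(\R^2 \times V, \tau)$ outside a compact set.
There $\tau^{10} = 0$, as $\dim \mathcal J = 12$.
For large $b$, the form $\tau_E + b \, \omega_0$ is symplectic on the compact set, because $\tau_E$ is symplectic on the fibers.
Outside, it is symplectic for every $b > 0$, as one sees by rescaling $r$ and $p$.
The same rescaling reduces to the case $b = 1$.
Now take $D$ and $R$ large.
\end{proof}

\section{The closed examples} \label{sec:closed}
Bugaenko \cite{Bug} found a compact Coxeter polytope in $\Hyp^8$.
Let $\Lambda \subset G$ be the orientation preserving subgroup of its reflection group.
The quotient $\Hyp^8 / \Lambda$ is the double of the polytope, and so is homeomorphic to $S^8$.
The standard faithful representation of a Coxeter group has entries in the ring of integers of a number field.
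By restriction of scalars, $\Lambda$ embeds in some $GL_k (\Z)$.
For $n \ge 3$, the kernel $\Lambda (n)$ of reduction modulo $n$ is torsion free.
Put
	\[ \Gamma_n = \Lambda / \Lambda (n), \qquad B_n = \Lambda (n) \backslash \Hyp^8, \qquad Z_n = \Lambda (n) \backslash \mathcal Z. \]
Then $Z_n$ is a closed symplectic manifold of dimension $20$ with a symplectic action of $\Gamma_n$.

\begin{lemma} \label{lem:covers}
\begin{enumerate}
\item $H^1 (Z_n)^{\Gamma_n} = 0$ and $H^2 (Z_n)^{\Gamma_n} = \R [\omega]$.
\item The injectivity radius of $B_n$ is at least $c \log n - O (1)$, for some $c > 0$.
\item The number $N_n = v^{-1} \int_{Z_n} \omega^{10}$ is $O (n^{k^2})$, and is an integer for infinitely many $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mathcal J$ is simply connected with $H^2 (\mathcal J) = \R [\tau]$, we have $H^1 (Z_n) = H^1 (B_n)$ and $H^2 (Z_n) = H^2 (B_n) \oplus \R [\omega]$.
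Part (1) follows from $H^* (B_n)^{\Gamma_n} = H^* (S^8)$.

A nontrivial element of $\Lambda (n)$ has a matrix entry of absolute value at least $n - 1$.
So its word length in $\Lambda$ is at least a constant times $\log n$.
As $\Lambda$ is cocompact, the element moves every point of a fixed compact fundamental domain by at least $2c \log n - O (1)$.
Since $\Lambda (n)$ is normal, this proves (2).

By (1), the line $\R [\omega]$ is rational, and $[\omega]$ takes the value $1$ on a line in $\CP^3$.
So $[\omega]$ is a rational class, and $N_n$ is a fixed positive rational multiple of $| \Gamma_n | \le n^{k^2}$.
For each prime $\ell$, the index $[\Lambda (\ell) : \Lambda (\ell^i)]$ is a power of $\ell$ that tends to infinity with $i$.
Hence any given integer divides $| \Gamma_n |$ for all sufficiently divisible $n$.
\end{proof}

\begin{prop} \label{pro:fiber}
There are a closed connected smooth manifold $Y$ of dimension $20$, a smooth action on $Y$ of a finitely generated free group $F$, and an integer $m_0$, such that
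\begin{enumerate}
\item $Y \times \T^{2 m_0}$ has an $F$-invariant topological symplectic structure;
\item $H^1 (Y)^F = 0$, and $a^{10} = 0$ for every $a \in H^2 (Y)^F$.
\end{enumerate}
\end{prop}

Here $F$ acts trivially on the torus, and invariance means that its elements are locally symplectic in the charts.

\begin{proof}
Let $D$, $R$ and $E$ be as in Lemma~\ref{lem:surgery}.
By Lemma~\ref{lem:covers}(3), there is a constant $b$ such that $T = b \, n^{k^2}$ exceeds $N_n \cdot {\rm area} (D)$ for all $n$.
Fix $\kappa < c / (2 k^2)$, and apply Theorem~\ref{thm:room} with $A = V_R$; we may assume $A \subset K$.
After a translation by $2$ in $s$, which we suppress, Lemma~\ref{lem:splitting} places a neighborhood of the box $[-1,3] \times [-1,T^\kappa] \times K$ in $\mathcal Z$, over a closed ball of radius $2 \kappa k^2 \log n + O (1)$.
Fix a large $n$ for which $N = N_n$ is an integer and this radius is less than the injectivity radius of $B_n$.
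Write $Z = Z_n$, and let $m_0$ and $\Phi$ be given by Theorem~\ref{thm:room}.
The part $\mathcal K$ of $\mathcal Z$ over the ball embeds in $Z$ under the projection $\pi \colon \mathcal Z \to Z$.

\emph{The atlas.}
On $Z \times \T^{2 m_0}$, use the Darboux charts of the product form outside the box.
On a neighborhood of the box, use $\Phi$ followed by Darboux charts of $\R^2 \times V \times \T^{2 m_0}$.
The transition maps are locally symplectic.
Near $\Delta \times V_R \times \T^{2 m_0}$, this structure is that of the smooth product form in which $\Delta$ carries the area form $\Phi_0^* (dr \wedge ds)$.
Its total area is at least $T$.
So there are $N$ disjoint embeddings $e_i \colon D \to \Delta$ that are symplectic for this area form.
Let $Y$ be obtained from $Z$ by replacing each $e_i (D) \times V_R$ by a copy of $E$.
On each $E \times \T^{2 m_0}$, use the product of $\tau_E + \omega_0$ and the form of the torus.
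By Lemma~\ref{lem:surgery}, this gives a topological symplectic structure on $Y \times \T^{2 m_0}$.

\emph{The action.}
Let $\gamma \in \Gamma_n$, and choose a path $g_t$ in $G$ from the identity to a lift of $\gamma$.
By the bound on the injectivity radius, $\pi \circ g_t$ is an isotopy of symplectic embeddings of a simply connected neighborhood of $\mathcal K$.
Cutting off its Hamiltonian gives a Hamiltonian isotopy $\psi_t$ of $Z$ with $\psi_t \circ \pi = \pi \circ g_t$ on $\mathcal K$.
So $\psi_1^{-1} \circ \gamma$ is a symplectic diffeomorphism that is isotopic to $\gamma$ and is the identity on $\pi (\mathcal K)$.
All our modifications took place over the interior of $\pi (\mathcal K)$.
Hence this map induces a diffeomorphism of $Y$ that preserves the structure on $Y \times \T^{2 m_0}$.
Let $F$ be the free group on the set $\Gamma_n$, acting by these maps.

\emph{The cohomology.}
Let $Y^\circ$ be the common part of $Y$ and $Z$.
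Both $E$ and $D \times V_R$ are bundles of eight-dimensional disks over closed manifolds.
So for $i \le 2$, restriction gives $F$-equivariant isomorphisms $H^i (Y) \cong H^i (Y^\circ) \cong H^i (Z)$.
By Lemma~\ref{lem:covers}(1), $H^1 (Y)^F = 0$, and $H^2 (Y)^F$ is spanned by any class that restricts to $[\omega]$ on $Y^\circ$.
On the $i$-th removed piece, $\omega = \tau + d\mu_i$ for a one-form $\mu_i$ pulled back from $D \times T^* S^6$.
Extend $\omega |_{Y^\circ}$ to a closed form $\omega_Y$ on $Y$ by $\tau_E + d\mu_i$.
By Stokes' theorem, the terms of the tenth power that contain $d\mu_i$ have the same integral over the old piece and the new one.
Since $\tau^{10} = 0$, we conclude that
	\[ \int_Y \omega_Y^{10} = \int_Z \omega^{10} + N \int_E \tau_E^{10} = N v - N v = 0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By R.~E.~Gompf's theorem \cite{Gom}, every finitely presented group is the fundamental group of a closed symplectic four-manifold.
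Let $W$ be such a manifold with $\pi_1 (W) = F$, and put $X = \widetilde W \times_F Y$.
For $m \ge m_0$, the manifold $M = X \times \T^{2m}$ is a flat bundle over $W$ with fiber $Y' = Y \times \T^{2m}$.
The monodromy preserves the topological symplectic structure of $Y'$.
So products of Darboux charts of $W$ and charts of $Y'$ define a topological symplectic structure on $M$.

Write $\dim Y' = 2d$.
By Proposition~\ref{pro:fiber} and the K\"unneth formula, $H^2 (Y')^F = H^2 (Y)^F \oplus H^2 (\T^{2m})$, and the $d$-th power of every class in this space vanishes.

Let $W_0$ be a wedge of circles with fundamental group $F$, and let $M_0 \to W_0$ be the flat bundle with fiber $Y'$.
Then $M$ is the pull-back of $M_0$ under a map $W \to W_0$ that induces the identity of $F$.
We claim that
	\[ H^2 (W) \oplus H^2 (M_0) \longrightarrow H^2 (M) \]
is onto.
Indeed, the Serre spectral sequence of $M_0$ degenerates, and $H^2 (M_0)$ has the graded pieces $H^2 (Y')^F$ and $H^1 (F; H^1 (Y'))$.
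These map isomorphically to the terms $E_2^{0,2}$ and $E_2^{1,1}$ for $M$.
The remaining term $E_2^{2,0}$ is $H^2 (W)$.

Thus every $a \in H^2 (M)$ is a sum $w + a_0$ of classes pulled back from $W$ and $M_0$.
We have $w^3 = 0$, and $a_0^{d + 1} = 0$ because $M_0$ has dimension $2d + 1$.
Therefore
	\[ \langle a^{d + 2}, [M] \rangle = \binom{d + 2}{2} \, \langle w^2, [W] \rangle \, \langle a_0^d, [Y'] \rangle = 0, \]
since the restriction of $a_0$ to the fiber is $F$-invariant.
As $M$ is connected and oriented of dimension $2 (d + 2) = 2 (12 + m)$, this proves the theorem.
\end{proof}

\end{document}
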